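\documentclass[oneside,a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Dom}{\mathsf{Dom}}
\newcommand{\Ran}{\mathsf{R}}
\newcommand{\Nul}{\mathsf{N}}
\newcommand{\ca}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
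\numberwithin{equation}{section}

\begin{document}
\title[Quadratic Estimates without Doubling]{Quadratic Estimates for Dirac Operators\\ without Volume Doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global quadratic estimates, and hence bounds for the holomorphic functional calculus, for Dirac operators perturbed by bounded measurable accretive coefficients on manifolds that need not be doubling. The estimates hold on every complete spin manifold with nonnegative scalar curvature. The constants depend only on the dimension and on the bounds for the coefficients, and nothing is assumed about Ricci curvature, injectivity radius or volume growth. The proof uses a reproducing formula whose terms are martingale differences along a Markov chain. We also prove the homogeneous Kato square root estimate for differential forms on real hyperbolic space. This includes the degrees in which there is no spectral gap, and in particular the Maxwell operator on hyperbolic $3$-space.
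\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{sec:intro}

The boundedness of the Cauchy integral on Lipschitz curves~\cite{CMM} and the solution of the Kato square root problem~\cite{AHLMT} are instances of one inequality. Let $D$ be a self-adjoint operator on the space $L^2(\cV)$ of sections of a Hermitian vector bundle, and let $B$ be a measurable field of endomorphisms of $\cV$ such that, for some $\lambda,\Lambda>0$,
\begin{equation}\label{acc}
\re\langle B(x)\zeta,\zeta\rangle\geq\lambda|\zeta|^2
\quad\text{and}\quad |B(x)\zeta|\leq\Lambda|\zeta|
\qquad\forall\zeta\in\cV_x,\ \text{a.e. }x.
\end{equation}
The inequality in question is the \textit{global quadratic estimate}
\begin{equation}\tag{Q}\label{Q}
\int_0^\infty\|tDB(I+t^2(DB)^2)^{-1}u\|^2\,\frac{dt}{t}\lesssim\|u\|^2\qquad\forall u\in L^2(\cV).
\end{equation}
When it holds for $B$ and $B^*$, the operator $DB$ has a bounded holomorphic functional calculus. Axelsson, Keith and McIntosh~\cite{AKM} obtained such estimates for a large class of first-order systems on $\R^n$ and on compact manifolds.

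Our starting point is the work of Auscher, McIntosh and Morris~\cite{AMM}, which builds on the Hardy spaces of differential forms in~\cite{AMcR}. They construct Hardy spaces for any operator on a doubling space that is bisectorial, has a bounded holomorphic functional calculus and satisfies off-diagonal estimates. When $D$ is a Dirac operator on a complete manifold, the first and third properties hold for $DB$ regardless of the geometry. The second amounts to~\eqref{Q}, and we ask how much geometry it needs.

Most of the known results on noncompact manifolds are local, in that they concern the part of the integral in~\eqref{Q} where $t\leq1$. Morris~\cite{Mo} treated submanifolds with bounded second fundamental form. Bandara and McIntosh~\cite{BM} treated manifolds with bounded Ricci curvature and positive injectivity radius, and Auscher, Morris and Ros\'en~\cite{AMR} removed the upper Ricci bound. McIntosh asked for global estimates on manifolds (see the introduction of~\cite{BR}). Brocchi and Ros\'en~\cite{BR} recently obtained them on products of $\R^k$ with a closed manifold, and there is an axiomatic result for doubling spaces in~\cite{Ba}. All of these proofs use volume doubling and a Poincar\'e inequality at the scales concerned. Our purpose is to obtain global estimates in two settings where doubling is unavailable.

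In the first setting, $M$ is a complete Riemannian manifold of dimension $n\geq2$, and $D$ is the Dirac operator of a Dirac bundle $\cV$ of rank $N$ (see~\cite[Chapter~II]{LM}). The Bochner formula reads $D^2=\nabla^*\nabla+\cR$, and we let $\rho(x)$ denote the least eigenvalue of $\cR(x)$. For the spinor bundle of a spin manifold, $\rho=\frac14\scal$. We assume that
\begin{equation}\tag{C$_\gamma$}\label{C}
\int_M|d\phi|^2+\gamma\rho|\phi|^2\geq0\qquad\forall\phi\in C_c^\infty(M)
\end{equation}
for a suitable $\gamma>0$. This holds for every $\gamma$ when $\rho\geq0$, and it becomes weaker as $\gamma$ decreases.

Let us describe the argument. The estimate~\eqref{Q} follows from Schur's test if each $u$ in the range of $D$ has a reproducing formula
\begin{equation}\label{rep}
u=\sum_ju_j,\qquad u_j=Dv_j,\qquad \sum_j\big(4^j\|DBu_j\|^2+4^{-j}\|v_j\|^2\big)\lesssim\|u\|^2.
\end{equation}
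There are no dyadic cubes on $M$ from which to build such a formula, so we leave the manifold. When $\rho\geq0$, the semigroup $e^{-tD^2}$ is dominated by the scalar heat semigroup. After discretisation, this lets us represent it by a Markov chain that carries a unitary transport along its paths. The path space has a filtration, and $B$ lifts to an accretive matrix function on it. We take martingale differences adapted to this function and average them back to $M$. The result is~\eqref{rep}.

\begin{Thm}\label{Thm:main}
Suppose that $M$ is a complete Riemannian manifold and that $D$ is a Dirac operator on $L^2(\cV)$ for which~\eqref{C} holds with some $\gamma\in(\frac{n-1}{n},1]$. If $B$ satisfies~\eqref{acc}, then~\eqref{Q} holds and $DB$ has a bounded holomorphic functional calculus. Moreover, $\Dom(\sqrt{DBD})=\Dom(D)$ and
\[
\|\sqrt{DBD}\,u\|\eqsim\|Du\|\qquad\forall u\in\Dom(D).
\]
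The constants in~\eqref{Q} and in this equivalence depend only on $n$, $N$, $\gamma$, $\lambda$ and $\Lambda$. In particular, these conclusions hold for the Atiyah--Singer Dirac operator on every complete spin manifold with nonnegative scalar curvature.
\end{Thm}

A manifold with nonnegative scalar curvature can have exponential volume growth, Ricci curvature unbounded below and zero injectivity radius. The theorem also applies to every complete, two-sided, stable minimal hypersurface in a spin manifold with nonnegative scalar curvature, since such a hypersurface satisfies~\eqref{C} with $\gamma=2$ by the argument of Schoen and Yau~\cite{SY}. An arbitrary lower bound on $\rho$ gives the local estimate.

\begin{Thm}\label{Thm:local}
Suppose that $M$ is a complete Riemannian manifold and that $D$ is a Dirac operator on $L^2(\cV)$ with $\rho\geq-\kappa^2$ for some $\kappa>0$. If $B$ satisfies~\eqref{acc}, then
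\[
\int_0^{1/\kappa}\|tDB(I+t^2(DB)^2)^{-1}u\|^2\,\frac{dt}{t}\lesssim\|u\|^2\qquad\forall u\in L^2(\cV),
\]
where the constant depends only on $N$, $\lambda$ and $\Lambda$.
\end{Thm}

The second setting is that of differential forms on the real hyperbolic space $\Hy^n$. Theorem~\ref{Thm:main} does not apply there. The curvature hypothesis fails, and the operator $d$ in the Kato problem is not elliptic. When $n$ is odd, the spectrum of $d^*d$ on coexact $\frac{n-1}{2}$-forms reaches down to zero (see~\cite{Do}), so the large scales cannot be disposed of by a spectral gap. At those scales the off-diagonal decay of the resolvents is far too weak to compensate for the growth of balls. We replace the resolvents by a family of strictly local seminorms and obtain the following result.

\begin{Thm}\label{Thm:hyp}
Suppose that $n\geq2$ and that $\cD$ is either the Hodge--Dirac operator $d+d^*$ on $L^2(\wedge T^*\Hy^n)$ or the operator $\left[\begin{smallmatrix}0&d^*\\ d&0\end{smallmatrix}\right]$ on the sum of two copies of that space. If $B$ satisfies~\eqref{acc}, then $\cD B$ satisfies~\eqref{Q} and has a bounded holomorphic functional calculus. In particular, if $A$ satisfies~\eqref{acc} on $\wedge T^*\Hy^n$, then $\Dom(\sqrt{d^*Ad})=\Dom(d)$ and
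\[
\|\sqrt{d^*Ad}\,u\|\eqsim\|du\|\qquad\forall u\in\Dom(d).
\]
\end{Thm}

For vector fields on $\Hy^3$, this is the estimate $\|\sqrt{\curl A\curl}\,u\|\eqsim\|\curl u\|$.

These results have some limitations. Theorems~\ref{Thm:main} and~\ref{Thm:local} concern elliptic first-order systems, and they do not give the Kato estimate for $-\operatorname{div}A\nabla$ under a scalar curvature bound. We do not know whether the threshold $\frac{n-1}{n}$ is optimal. We also do not address the question in~\cite{AMM} about embedding Hardy spaces in $L^p$ without ultracontractivity.

The paper is organised in the following way. Section~\ref{sec:prelim} collects the operator theory that we need. Section~\ref{sec:dom} proves~\eqref{Q} for operators with dominated semigroups on a general measure space, and Theorems~\ref{Thm:main} and~\ref{Thm:local} are deduced in Section~\ref{sec:dirac}. Theorem~\ref{Thm:hyp} is proved in Section~\ref{sec:hyp}, except for an estimate on the unperturbed operator that is deferred to the appendix in Section~\ref{sec:app}.

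\section{Notation and Preliminaries}\label{sec:prelim}

We write $\Dom(T)$, $\Ran(T)$ and $\Nul(T)$ for the domain, range and null space of an operator $T$. The $L^2$ norm is $\|\cdot\|$, the $L^2$ norm over a set $E$ is $\|\cdot\|_E$, and $\ca_E$ is the characteristic function of $E$. Implicit constants depend only on $\lambda$, $\Lambda$, the rank $N$, and the other parameters named in the hypotheses at hand. A \textit{coefficient} is a multiplication operator that satisfies~\eqref{acc}. Symmetric, smooth, first-order operators with bounded principal symbol on a complete manifold are essentially self-adjoint on $C_c^\infty$ by~\cite{Ch}, and we always use their closures. The domain of such an operator $D$ thus consists of all $u\in L^2$ with $Du\in L^2$ in the sense of distributions.

Suppose that $D$ is self-adjoint and that $B$ is a coefficient. For $t>0$, set
\[
P_t=(I+t^2(DB)^2)^{-1}\qquad\text{and}\qquad\Theta_t=tDBP_t.
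\]
The following facts are standard (see~\cite{ADM,AKM} and~\cite[Proposition~3.3]{AAM}). The operator $DB$ is bisectorial. The resolvents $(I\pm itDB)^{-1}$ are uniformly bounded, and $P_t$ and $\Theta_t$ are linear combinations of them. There is a topological splitting
\begin{equation}\label{split}
L^2(\cV)=B^{-1}\Nul(D)\oplus\overline{\Ran(D)},
\end{equation}
the operators $\Theta_t$ vanish on the first summand, and
\begin{equation}\label{cald}
u=2\int_0^\infty\Theta_t^2u\,\frac{dt}{t}\qquad\forall u\in\overline{\Ran(D)}.
\end{equation}
The adjoint of $DB$ is similar to $DB^*$. Therefore, if~\eqref{Q} holds for both $B$ and $B^*$, then $DB$ has a bounded holomorphic functional calculus. In that case $\sqrt{(DB)^2}$ and $DB$ have the same domain, and $\|\sqrt{(DB)^2}u\|\eqsim\|DBu\|$. When $\Gamma$ is closed and densely defined, and
\begin{equation}\label{block}
D=\begin{bmatrix}0&\Gamma^*\\ \Gamma&0\end{bmatrix},\qquad B=\begin{bmatrix}I&0\\0&A\end{bmatrix},
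\end{equation}
the first component of this equivalence is the Kato estimate $\|\sqrt{\Gamma^*A\Gamma}\,u\|\eqsim\|\Gamma u\|$, together with the equality of domains. It is thus enough to prove~\eqref{Q} for all coefficients.

The identities $\Theta_tw=P_t(tDBw)$ and $\Theta_tDv=t^{-1}(I-P_t)B^{-1}v$ show that
\begin{equation}\label{two}
\|\Theta_tw\|\lesssim t\|DBw\|\qquad\text{and}\qquad\|\Theta_tDv\|\lesssim t^{-1}\|v\|
\end{equation}
whenever $Bw$ and $v$ are in $\Dom(D)$. It follows that~\eqref{Q} depends on $D$ only through the seminorm $\|Du\|$. This principle is due to Auscher, McIntosh and Nahmod~\cite{AMN}, who express it in terms of interpolation. We include a direct proof.

\begin{Prop}\label{Prop:comp}
Suppose that $D$ and $D_0$ are self-adjoint operators with the same domain, on which $\|Du\|\eqsim\|D_0u\|$. If $B$ is a coefficient and $D_0B$ satisfies~\eqref{Q}, then so does $DB$.
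\end{Prop}

\begin{proof}
The null spaces of $D$ and $D_0$ coincide, so by~\eqref{split} we may assume that $u\in\overline{\Ran(D_0)}$. If $z\in\Dom(D_0)$, then $|\langle D_0z,\phi\rangle|\lesssim\|z\|\|D\phi\|$ for all $\phi\in\Dom(D)$. Hence $D_0z=Dv$ for some $v\in\Dom(D)$ with $\|v\|\lesssim\|z\|$.

Let $P_s^0$ and $\Theta_s^0$ denote the operators associated with $D_0B$, and set $g_s=\Theta_s^0u$ and $w_s=\Theta^0_sg_s$. We have $\|DBw_s\|\eqsim\|D_0Bw_s\|\lesssim s^{-1}\|g_s\|$. We also have $w_s=D_0(sBP_s^0g_s)=Dv_s$ with $\|v_s\|\lesssim s\|g_s\|$. Thus~\eqref{cald} and~\eqref{two} give
\[
\|\Theta_tu\|\leq2\int_0^\infty\|\Theta_tw_s\|\,\frac{ds}{s}\lesssim\int_0^\infty\min\Big\{\frac ts,\frac st\Big\}\|\Theta_s^0u\|\,\frac{ds}{s},
\]
and Schur's test finishes the proof.
\end{proof}

\section{Operators with Dominated Semigroups}\label{sec:dom}

In this section, $M$ is a $\sigma$-finite measure space for which $L^2(M)$ is separable, and $L^2(\cV)=L^2(M;\C^N)$. No metric is needed. A Hermitian bundle over a manifold takes this form after choosing a measurable orthonormal frame.

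\begin{Def}\label{Def:dom}
A nonnegative self-adjoint operator $L$ on $L^2(\cV)$ is called \textit{dominated} when there is a nonnegative self-adjoint operator $L_0$ on $L^2(M)$ such that
\[
|e^{-tL}u|\leq e^{-tL_0}|u|\quad\text{a.e.}\qquad\forall t>0,\ \forall u\in L^2(\cV).
\]
\end{Def}

The operators $e^{-tL_0}$ then preserve positivity, but they are not required to be bounded on $L^\infty$. Positivity and Minkowski's inequality show that $L\oplus L$ is dominated whenever $L$ is.

\begin{Thm}\label{Thm:dom}
Suppose that $D$ is self-adjoint on $L^2(\cV)$ and that there is a dominated operator $L$ such that $\Dom(D)=\Dom(L^{1/2})$ and $\|Du\|\eqsim\|L^{1/2}u\|$. If $B$ is a coefficient, then~\eqref{Q} holds. The constant depends only on $N$, $\lambda$, $\Lambda$ and the constants in this equivalence.
\end{Thm}

Multiplicative perturbations of elliptic operators were treated under heat kernel bounds by McIntosh and Nahmod~\cite{MN} and by Duong and Ouhabaz~\cite{DO}. We use instead the adapted martingales of Coifman, Jones and Semmes~\cite{CJS} (see~\cite{CGQ} for general filtrations). The next lemma is a matrix version of their estimate.

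\begin{Lem}\label{Lem:mart}
Suppose that $\Omega$ is a finite set with a finite measure, and that $I=\E_0,\E_1,\dots,\E_\nu$ are the conditional expectations onto a decreasing sequence of $\sigma$-algebras. Let $b$ be an $N\times N$ matrix function on $\Omega$ satisfying~\eqref{acc}. If $f\in L^2(\Omega;\C^N)$ and $g_j=(\E_jb)^{-1}\E_jf$, then
\[
\E_{j+1}\big(b(g_j-g_{j+1})\big)=0\qquad\text{and}\qquad\sum_{j=0}^{\nu-1}\|g_j-g_{j+1}\|^2\lesssim\|f\|^2,
\]
where the constant is independent of $\Omega$ and $\nu$.
\end{Lem}

\begin{proof}
Set $b_j=\E_jb$ and $f_j=\E_jf$. Each $b_j$ satisfies~\eqref{acc}, so $|b_j^{-1}|\leq1/\lambda$. The first assertion holds because $\E_j(bg_j)=f_j$ for all $j$. For the second, we write
\[
b_j(g_j-g_{j+1})=(f_j-f_{j+1})-(b_j-b_{j+1})b_{j+1}^{-1}f_{j+1}.
\]
The differences $f_j-f_{j+1}$ are orthogonal, so it remains to bound $\sum_j\int\delta_j|f_{j+1}|^2$, where $\delta_j=|b_j-b_{j+1}|_{\mathrm{HS}}^2$ is defined with the Hilbert--Schmidt norm.

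Set $m_j=\max_{i>j}|f_i|^2$ for $j<\nu$, and $m_\nu=0$. The function $m_i-m_{i+1}$ is nonnegative and is fixed by $\E_{i+1}$. The orthogonality of martingale differences gives $\E_{i+1}\sum_{j\leq i}\delta_j=\E_{i+1}|b-b_{i+1}|^2_{\mathrm{HS}}\leq N\Lambda^2$. Summation by parts and Doob's maximal inequality now yield
\[
\sum_j\int\delta_jm_j=\sum_i\int(m_i-m_{i+1})\sum_{j\leq i}\delta_j\leq N\Lambda^2\int m_0\leq4N\Lambda^2\|f\|^2.\qedhere
\]
\end{proof}

We next obtain the reproducing formula~\eqref{rep} on a finite set. The construction is Rota's dilation~\cite{Ro}, with random unitary matrices inserted so that it applies to sections and commutes with the coefficient.

\begin{Prop}\label{Prop:rep}
Suppose that $M$ is a finite set with counting measure and that $S=(S_{xy})$ is a nonnegative self-adjoint operator on $\ell^2(M;\C^N)$. Assume that its blocks satisfy $|S_{xy}|\leq G_{xy}$, where $G$ is a symmetric scalar matrix with $\|G\|<1$ on $\ell^2(M)$, and set $D=(I-S)^{1/2}$. If $B$ is a coefficient, $u\in\ell^2(M;\C^N)$ and $\nu\in\N$, then there exist $u_0,\dots,u_{\nu-1}$ such that
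\[
\Big\|u-\sum_{j<\nu}u_j\Big\|\lesssim\|G\|^{4^\nu-1}\|u\|
\quad\text{and}\quad
\sum_{j<\nu}\big(4^j\|DBu_j\|^2+4^{-j}\|D^{-1}u_j\|^2\big)\lesssim\|u\|^2.
\]
Moreover, $DB$ satisfies~\eqref{Q}. All constants depend only on $N$, $\lambda$ and $\Lambda$.
\end{Prop}

\begin{proof}
We first construct the Markov chain. The function $h=\sum_{k\geq0}G^k\ca_M$ is strictly positive and satisfies $Gh\leq h$. Define
\[
p_{xy}=G_{xy}h_y/h_x\quad\text{for }x\neq y,\qquad p_{xx}=1-\sum_{y\neq x}p_{xy}\geq G_{xx}.
\]
Then $p$ is a stochastic matrix with $h_x^2p_{xy}=h_y^2p_{yx}$, and there are contractions $K_{xy}$ on $\C^N$ such that $S_{xy}h_y/h_x=p_{xy}K_{xy}$. By the singular value decomposition, we can write $K_{xy}=\frac12(U^+_{xy}+U^-_{xy})$ with unitary matrices $U^\pm_{xy}$.

Set $\tau=4^\nu-1$. Let $\Omega$ consist of all $(x_0,\dots,x_\tau,\epsilon_1,\dots,\epsilon_\tau)$ in $M^{\tau+1}\times\{+,-\}^\tau$, and give each point the mass
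\[
2^{-\tau}h_{x_\tau}^2\,p_{x_\tau x_{\tau-1}}\cdots p_{x_1x_0}.
\]
Each coordinate $x_k$ has distribution $h^2$. Let $E_k$ be the conditional expectation given $x_k,\dots,x_\tau$ and $\epsilon_{k+1},\dots,\epsilon_\tau$. Define unitary matrices by $W_\tau=I$ and $W_k=W_{k+1}U^{\epsilon_{k+1}}_{x_{k+1}x_k}$, and define isometries $J_k:\ell^2(M;\C^N)\to L^2(\Omega;\C^N)$ by
\[
J_ku=W_k\,u(x_k)/h_{x_k}.
\]
Averaging over $\epsilon_{k+1}$ and $x_k$ gives
\[
E_{k+1}J_ku=W_{k+1}\sum_yp_{x_{k+1}y}K_{x_{k+1}y}\,u(y)/h_y=J_{k+1}Su.
\]
Writing $J=J_0$, we thus have $E_kJ=J_kS^k$. It follows that $J^*E_k=S^kJ_k^*$ and that $\|(I-E_k)Ju\|^2=\langle(I-S^{2k})u,u\rangle$. Since $0\leq S\leq\|G\|<1$, the spectral theorem gives
\begin{equation}\label{dil}
\|DJ^*E_k\|\leq(2k+1)^{-1/2}\qquad\text{and}\qquad\|D^{-1}J^*(I-E_k)\|\leq(2k)^{1/2}.
\end{equation}

We now lift the coefficient. The matrix function $b=W_0B(x_0)^{-1}W_0^*$ satisfies~\eqref{acc} with the constants $\lambda/\Lambda^2$ and $1/\lambda$. We have $b^*J=J(B^*)^{-1}$, hence $BJ^*b=J^*$. Apply Lemma~\ref{Lem:mart} with $\E_j=E_{4^j-1}$ and $f=Ju$, and set
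\[
u_j=J^*b(g_j-g_{j+1}),\qquad a_j=\|g_j-g_{j+1}\|.
\]
Since $bg_0=Ju$, we have $u-\sum_{j<\nu}u_j=J^*bg_\nu$, and $\|g_\nu\|\lesssim\|E_\tau Ju\|=\|S^\tau u\|$. This proves the first estimate. Moreover,
\[
Bu_j=J^*\E_j(g_j-g_{j+1})\qquad\text{and}\qquad u_j=J^*(I-\E_{j+1})b(g_j-g_{j+1}).
\]
Therefore~\eqref{dil} gives $\|DBu_j\|\lesssim2^{-j}a_j$ and $\|D^{-1}u_j\|\lesssim2^ja_j$. The second estimate follows because $\sum_ja_j^2\lesssim\|u\|^2$.

Finally, \eqref{two} shows that $\|\Theta_tu_j\|\lesssim\min\{2^{-j}t,2^j/t\}a_j$. Schur's test then gives $\int_0^\infty\|\Theta_t\sum_{j<\nu}u_j\|^2\frac{dt}{t}\lesssim\|u\|^2$. We obtain~\eqref{Q} by letting $\nu\to\infty$ and using Fatou's lemma.
\end{proof}

The constants above do not depend on the finite set, so we can pass to the limit.

\begin{proof}[Proof of Theorem~\ref{Thm:dom}]
By Proposition~\ref{Prop:comp}, we may assume that $D=L^{1/2}$. Fix $\epsilon>0$ and set $S=e^{-\epsilon^2}e^{-\epsilon L}$ and $G=e^{-\epsilon^2}e^{-\epsilon L_0}$. Choose finite families of disjoint sets of finite positive measure such that the orthogonal projections $\Pi_i$ onto the associated spaces of simple functions converge strongly to $I$. If $X$ and $Y$ are two such sets and $\zeta,\zeta'\in\C^N$ are unit vectors, then
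\[
|\langle S(\ca_Y\zeta),\ca_X\zeta'\rangle|\leq\langle G\ca_Y,\ca_X\rangle.
\]
Hence, in the basis of normalised characteristic functions, the compressions $\Pi_iS\Pi_i$ and $\Pi_iG\Pi_i$ satisfy the hypotheses of Proposition~\ref{Prop:rep}. The compression $\Pi_iB\Pi_i$ multiplies by the averages of $B$, which satisfy~\eqref{acc}. Thus~\eqref{Q} holds, uniformly in $i$ and $\epsilon$, for the operators
\[
T_i=(I-\Pi_iS\Pi_i)^{1/2}\,\Pi_iB\Pi_i,
\]
which preserve $\Ran(\Pi_i)$ and vanish on its orthogonal complement. These operators converge strongly to $(I-S)^{1/2}B$. Their resolvents $(I\pm itT_i)^{-1}$ are uniformly bounded, so the resolvents converge strongly as well. Fatou's lemma and a change of variable in $t$ show that $D_\epsilon B$ satisfies~\eqref{Q} uniformly in $\epsilon$, where
\[
D_\epsilon=\epsilon^{-1/2}(I-e^{-\epsilon^2}e^{-\epsilon L})^{1/2}.
\]

Since $D_\epsilon^2\leq\epsilon+L$, the spectral theorem shows that $D_\epsilon w\to Dw$ as $\epsilon\to0$ for all $w\in\Dom(D)$. For each real $t$, it follows that
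\[
(I+itD_\epsilon B)^{-1}u-(I+itDB)^{-1}u=it(I+itD_\epsilon B)^{-1}(D-D_\epsilon)B(I+itDB)^{-1}u\to0.
\]
A second application of Fatou's lemma proves~\eqref{Q}.
\end{proof}

\begin{Rem}
Some hypothesis on $D$ is necessary, because the abstract Kato estimate is false (see~\cite{Mc}). The rank must also enter the constant, because every nonnegative matrix is dominated when $M$ is a single point.
\end{Rem}

\subsection{Quadratic Estimates for Dirac Operators}\label{sec:dirac}

We return to a Dirac operator $D=\sum_je_j\cdot\nabla_{e_j}$ on a complete manifold. If~\eqref{C} holds with $\gamma=1$, then $D^2$ is dominated. For smaller $\gamma$ this can fail, and we compare $D^2$ with $\nabla^*\nabla+\gamma\cR$ by means of the refined Kato inequality (see~\cite{CGH,Da}).

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Let $u\in C_c^\infty(\cV)$. At a point where $u\neq0$, choose an orthonormal frame with $e_1$ parallel to the gradient of $|u|$. Then $\big|d|u|\big|\leq|\nabla_{e_1}u|$. Clifford multiplication by a unit vector is an isometry, so
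\[
|\nabla_{e_1}u|\leq|Du|+\sum_{j\geq2}|\nabla_{e_j}u|\leq|Du|+\sqrt{n-1}\,\big(|\nabla u|^2-|\nabla_{e_1}u|^2\big)^{1/2}.
\]
Fix $\theta\in(\frac{n-1}{n},\gamma)$. Squaring and rearranging, we obtain $\big|d|u|\big|^2\leq\theta|\nabla u|^2+C|Du|^2$ almost everywhere, where $C$ depends only on $n$ and $\theta$. The Bochner formula and~\eqref{C}, applied to the Lipschitz function $|u|$, now give
\[
\|Du\|^2\geq\|\nabla u\|^2-\gamma^{-1}\big\|d|u|\big\|^2\geq(1-\theta/\gamma)\|\nabla u\|^2-C\gamma^{-1}\|Du\|^2.
\]
Hence $\|\nabla u\|\lesssim\|Du\|$, and so
\[
q(u):=\|\nabla u\|^2+\gamma\langle\cR u,u\rangle=\gamma\|Du\|^2+(1-\gamma)\|\nabla u\|^2\eqsim\|Du\|^2.
\]
As $C_c^\infty(\cV)$ is a core for $D$, the closure of $q$ has domain $\Dom(D)$. The associated self-adjoint operator $L$ satisfies $\|L^{1/2}u\|\eqsim\|Du\|$.

We claim that $L$ is dominated. Let $L_0$ be the Friedrichs extension of the scalar operator $d^*d+\gamma\rho$, which is nonnegative by~\eqref{C}. On a relatively compact open set the potentials are bounded, and the Kato--Simon inequality (see~\cite{HSU} and~\cite[Chapter~VII]{Gu}) states that the inequality in Definition~\ref{Def:dom} holds for the Dirichlet realisations of $\nabla^*\nabla+\gamma\cR$ and $d^*d+\gamma\rho$. It therefore holds for their resolvents. Along an exhaustion of $M$, these resolvents converge strongly to those of $L$ and $L_0$, because compactly supported sections are dense in the form domains. Thus $|(s+L)^{-1}u|\leq(s+L_0)^{-1}|u|$ for all $s>0$, and the claim follows from Euler's formula for the semigroups.

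Theorem~\ref{Thm:dom} now gives~\eqref{Q} for all coefficients. It also applies to $\left[\begin{smallmatrix}0&D\\ D&0\end{smallmatrix}\right]$, with $L\oplus L$ in place of $L$. The square root estimate then follows from~\eqref{block} with $\Gamma=D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:local}]
The self-adjoint operator $\widetilde D=\left[\begin{smallmatrix}D&\kappa\\ \kappa&-D\end{smallmatrix}\right]$ has square $L\oplus L$, where $L=\nabla^*\nabla+\cR+\kappa^2$. This is dominated, as in the previous proof, so Theorem~\ref{Thm:dom} applies to $\widetilde D(B\oplus B)$. The latter operator differs from $DB\oplus(-DB)$ by an operator of norm at most $\kappa\Lambda$. By the resolvent identity, the corresponding operators $\Theta_t$ differ in norm by at most $C\kappa t$. The result follows because $\int_0^{1/\kappa}(\kappa t)^2\frac{dt}{t}=\frac12$.
\end{proof}

\begin{Rem}
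Theorem~\ref{Thm:main} extends the theorem of Coifman, McIntosh and Meyer~\cite{CMM} to Lipschitz graphs in $M\times\R$. If $\varphi:M\to\R$ is Lipschitz, then Clifford multiplication by $d\varphi$ is bounded and skew-adjoint, so $B=(I-d\varphi\,\cdot\,)^{-1}$ is a coefficient. The substitution $U(x,s)=V(x,s-\varphi(x))$ turns the Cauchy--Riemann system $\partial_sU+DU=0$ into $\partial_sV+BDV=0$. The Cauchy projections for the two sides of the graph are the spectral projections of $BD$ for the right and left half-planes. They are bounded because $BD$ is similar to $DB$.
\end{Rem}

\begin{Rem}
Suppose that the manifold in Theorem~\ref{Thm:main} is also doubling. The resolvents of $DB$ satisfy off-diagonal estimates by the argument in~\cite[Proposition~5.2]{AKM}, so $DB$ satisfies hypotheses (H1)--(H3) of~\cite{AMM} with $m=1$. The results in~\cite[Section~3]{AMM} that use only those hypotheses therefore apply to it. For example, the spaces $E^p_{DB,\psi}(\cV)$ defined there are contained in $L^p(\cV)$ for $p\in[1,2]$ and suitable $\psi$.
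\end{Rem}

\section{Differential Forms on Hyperbolic Space}\label{sec:hyp}

We realise $\Hy^n$ as $\R\times\R^{n-1}$ with the metric $dr^2+e^{-2r}|dx|^2$. Set $\mu_k=\frac{n-1}{2}-k$ and write each differential form as
\[
\sum_ke^{\mu_kr}(a_k+dr\wedge b_k),
\]
where $a_k$ and $b_k$ are $k$-forms in $x$ that depend on $r$. The map that sends this form to $(a,b)=(\sum a_k,\sum b_k)$ is unitary from $L^2(\wedge T^*\Hy^n)$ onto $L^2(\R^n;\C^{2^n})$ with Lebesgue measure. It is a multiple of a unitary map on each fibre, so it preserves~\eqref{acc}. We work in this representation from now on. If $\mu$ denotes the matrix that multiplies $a_k$ and $b_k$ by $\mu_k$, then
\begin{align}\begin{split}\label{dform}
d(a,b)&=\big(e^rd_xa,\ (\partial_r+\mu)a-e^rd_xb\big),\\
d^*(a,b)&=\big(e^rd_x^*a+(\mu-\partial_r)b,\ -e^rd_x^*b\big).
\end{split}\end{align}

Let $\cD$ denote either operator in Theorem~\ref{Thm:hyp}. It acts on $\C^N$-valued functions, where $N=2^n$ or $N=2^{n+1}$, and in the second case $\mu$ acts on both copies. We note from~\eqref{dform} that, for scalar functions $\eta$ and constant vectors $\zeta$,
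\begin{equation}\label{comm}
|[\cD,\eta]u|\lesssim|d\eta||u|\qquad\text{and}\qquad|\cD\zeta|\lesssim|\mu\zeta|,
\end{equation}
where $|d\eta|^2=|\partial_r\eta|^2+e^{2r}|\nabla_x\eta|^2$. Define the energy
\[
\cE(z)=\|\partial_rz\|^2+\|e^r\nabla_xz\|^2+\|\mu z\|^2.
\]
The next lemma takes the place of the coercivity hypothesis in~\cite{AKM}. Its proof is given in Section~\ref{sec:app}.

\begin{Lem}\label{Lem:low}
Suppose that $D=d+d^*$. If $u\in\Dom(D)\cap\overline{\Ran(D)}$ and $\ell>0$, then
\begin{equation}\label{low}
\inf_z\big(\|u-z\|^2+\ell^2\cE(z)\big)\lesssim\ell\|Du\|\|u\|+\ell^2\|Du\|^2.
\end{equation}
\end{Lem}

The same estimate holds with $\cD$ in place of $D$. Indeed, for the second operator, a pair $(u_1,u_2)$ in $\Dom(\cD)\cap\overline{\Ran(\cD)}$ has $u_1\in\overline{\Ran(d^*)}$ and $u_2\in\overline{\Ran(d)}$. Both components then lie in $\Dom(D)\cap\overline{\Ran(D)}$, with $Du_1=du_1$ and $Du_2=d^*u_2$.

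We use boxes of the kind introduced by Hebisch and Steger~\cite{HS}. Let $\ell$ be an integer power of $2$. For $j\in\Z$, set $I=[j\ell,(j+1)\ell)$, and let $s$ be the least integer power of $2$ with $s\geq\ell e^{(j+3)\ell}$. The collection $\Delta_\ell$ consists of all boxes $Q=I\times C$, where $j\in\Z$ and $C$ is a dyadic cube in $\R^{n-1}$ of side $s$. We write $\ell(Q)=\ell$. Each $\Delta_\ell$ is a partition of $\R^n$, and $\Delta_{\ell/2}$ refines $\Delta_\ell$ because $s$ does not increase on passing to either half of $I$.

Let $Q^*$ be the interior of $3I\times3C$. The boxes $Q^*$ with $Q\in\Delta_\ell$ have bounded overlap, and $Q\subseteq R$ implies $Q^*\subseteq R^*$. On $Q^*$ we have $e^r\leq s/\ell$, so there exists $\eta\in C_c^\infty(Q^*)$ with $0\leq\eta\leq1$, $\eta=1$ on $Q$ and $|d\eta|\lesssim1/\ell$.

We call $Q$ \textit{small} when $\ell(Q)\leq1$ and \textit{large} otherwise. Let $\Pi_Q$ be the identity on $\C^N$ when $Q$ is small, and the orthogonal projection onto the null space of $\mu$ when $Q$ is large. We write $u_Q$ for the mean of $u$ over $Q$ and set $A_Qu=\Pi_Qu_Q$.

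\begin{Lem}\label{Lem:av}
If $u\in\Dom(\cD)\cap\overline{\Ran(\cD)}$, then
\begin{equation}\label{poin}
\sum_{Q\in\Delta_\ell}\|u-A_Qu\|_{Q^*}^2\lesssim\ell\|\cD u\|\|u\|+\ell^2\|\cD u\|^2.
\end{equation}
If $v\in\Dom(\cD)$, $Q\in\Delta_\ell$ and $\delta\in(0,1]$, then
\begin{equation}\label{canc}
|Q|^{1/2}|A_Q\cD v|\lesssim\delta^{1/2}\|\cD v\|_Q+\delta^{-1/2}\ell^{-1}\|v\|_Q.
\end{equation}
\end{Lem}

\begin{proof}
Let $Q=I\times C$ be as above, and suppose that $\cE(z)<\infty$. Set $I'=[(j+3)\ell,(j+4)\ell)$ and $\widetilde Q=[(j-1)\ell,(j+4)\ell)\times3C$. Let $g(x)$ be the mean of $z(\cdot,x)$ over $I'$, and let $c$ be the mean of $g$ over $3C$. The Poincar\'e inequality in $r$ gives $\|z-g\|_{Q^*}\lesssim\ell\|\partial_rz\|_{\widetilde Q}$. Since $s\leq2\ell e^r$ on $I'$, the Poincar\'e inequality in $x$ gives
\[
\|g-c\|_{Q^*}\lesssim s\|\nabla_xz\|_{I'\times3C}\lesssim\ell\|e^r\nabla_xz\|_{\widetilde Q}.
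\]
We may replace $c$ by $z_Q$ because $|Q^*|=3^n|Q|$. The nonzero eigenvalues of $\mu$ have modulus at least $\frac12$, so $|Q|^{1/2}|z_Q-A_Qz|\leq2\ell\|\mu z\|_Q$. The boxes $\widetilde Q$ have bounded overlap, hence $\sum_{Q\in\Delta_\ell}\|z-A_Qz\|^2_{Q^*}\lesssim\ell^2\cE(z)$. The same sum for $u-z$ is at most $C\|u-z\|^2$, so~\eqref{poin} follows from Lemma~\ref{Lem:low}.

For~\eqref{canc}, choose $\chi\in C_c^\infty$, supported in the interior of $Q$, such that $0\leq\chi\leq1$, $|d\chi|\lesssim(\delta\ell)^{-1}$ and $\chi=1$ on $Q$ except on a set of measure at most $C\delta|Q|$. If $\zeta$ is a unit vector in $\Ran(\Pi_Q)$, then $|\mu\zeta|\lesssim1/\ell$, whether $Q$ is small or large. Thus~\eqref{comm} gives $\|\cD(\chi\zeta)\|\lesssim\delta^{-1/2}\ell^{-1}|Q|^{1/2}$. It remains to write
\[
|Q|\langle A_Q\cD v,\zeta\rangle=\langle\cD v,(\ca_Q-\chi)\zeta\rangle+\langle v,\cD(\chi\zeta)\rangle
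\]
and apply the Cauchy--Schwarz inequality.
\end{proof}

Now fix a coefficient $B$, and let $P_t$ and $\Theta_t$ be associated with $\cD B$. In the Euclidean proof, the next step is to apply $\Theta_t$ to constant functions by summing its off-diagonal decay over distant cubes. For large $t$ that sum diverges on $\Hy^n$, so we measure $\Theta_tF$ by a local quantity instead.

\begin{Def}
For $Q\in\Delta_\ell$ and $F\in L^2(Q^*)$, define
\[
[F]_Q^2=\inf\big(\|h\|_{Q^*}^2+\ell^{-2}\|v\|^2_{Q^*}+\ell^2\|\cD BG\|^2_{Q^*}\big),
\]
where the infimum is over all $h,v,G\in L^2(Q^*)$ such that $\cD BG\in L^2(Q^*)$ and $F=h+\cD v+G$ in the sense of distributions on $Q^*$.
\end{Def}

This is the quotient of a Hilbert space norm, so it is a seminorm that satisfies the parallelogram law. It also satisfies $[F]_Q\leq\|F\|_{Q^*}$.

\begin{Prop}\label{Prop:loc}
It holds that $\displaystyle\int_0^\infty\|\Theta_tF\|^2\,\frac{dt}{t}\lesssim\sum_Q[F]_Q^2$ for all $F\in L^2$.
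\end{Prop}

\begin{proof}
Let $Q\in\Delta_\ell$ and $0<t\leq\ell$, and suppose that $F=h+\cD v+G$ on $Q^*$. Set
\[
p=P_tF-G,\qquad w=\Theta_tF-t^{-1}B^{-1}v,\qquad h'=t\cD BG-t^{-1}B^{-1}v.
\]
Since $P_tF+t\cD B\Theta_tF=F$ and $\Theta_tF=t\cD BP_tF$, we have
\[
p+t\cD Bw=h\qquad\text{and}\qquad w-t\cD Bp=h'\qquad\text{on }Q^*.
\]
Let $\eta$ be the cut-off function for $Q$ chosen above. Pair the first equation with $\eta^2Bp$ and the second with $\eta^2Bw$, and add the real parts. The symmetry of $\cD$ reduces the two terms that contain it to $t\re\langle Bw,[\cD,\eta^2]Bp\rangle$. Hence~\eqref{acc} and~\eqref{comm} give
\[
\|\eta p\|^2+\|\eta w\|^2\lesssim\big((t/\ell)\|w\|_{Q^*}+\|h\|_{Q^*}\big)\|\eta p\|+\|h'\|_{Q^*}\|\eta w\|.
\]
It follows that $\|w\|_Q\lesssim(t/\ell)\|w\|_{Q^*}+\|h\|_{Q^*}+\|h'\|_{Q^*}$. Taking the infimum over all decompositions of $F$, we obtain
\[
\|\Theta_tF\|_Q\lesssim(t/\ell)\|\Theta_tF\|_{Q^*}+(\ell/t)[F]_Q.
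\]
We square this and sum over $Q\in\Delta_\ell$. By bounded overlap, there exists $c\in(0,1)$ such that the first term can be absorbed when $t\leq c\ell$. Thus $\|\Theta_tF\|^2\lesssim\sum_{Q\in\Delta_\ell}[F]_Q^2$ for all $t\in(c\ell/2,c\ell]$, and these intervals partition $(0,\infty)$.
\end{proof}

The remaining two steps follow the plan of~\cite{AHLMT,AKM}, with these seminorms in place of $\Theta_t$. The first is the principal part approximation.

\begin{Prop}\label{Prop:pp}
It holds that $\sum_Q[u-A_Qu]_Q^2\lesssim\|u\|^2$ for all $u\in\overline{\Ran(\cD)}$.
\end{Prop}

\begin{proof}
For $k\in\Z$, the expression $N_k(u)=(\sum_{Q\in\Delta_{2^k}}[u-A_Qu]_Q^2)^{1/2}$ is a continuous seminorm on $L^2$. Write $u=\sum_{i\in\Z}u_i$, where $u_i=\ca_{(2^{-i-1},2^{-i}]}(|\cD|)u$. If $i\geq k$, then~\eqref{poin} gives $N_k(u_i)^2\lesssim2^{k-i}\|u_i\|^2$. If $i<k$, then $u_i=\cD v$ with $\|v\|\leq2^{i+1}\|u_i\|$, and
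\[
[u_i-A_Qu_i]_Q\leq2^{-k}\|v\|_{Q^*}+|Q^*|^{1/2}|A_Q\cD v|\qquad\forall Q\in\Delta_{2^k}.
\]
Using~\eqref{canc} with $\delta=2^{i-k}$, we obtain $N_k(u_i)^2\lesssim2^{i-k}\|u_i\|^2$. Therefore $N_k(u)\lesssim\sum_i2^{-|i-k|/2}\|u_i\|$. The result follows from Young's inequality and the orthogonality of the $u_i$.
\end{proof}

The second step is a Carleson estimate. For each box $Q$, let $\Gamma_Q$ be the nonnegative Hermitian matrix such that $|\Gamma_Q\zeta|=[\Pi_Q\zeta]_Q$ for all $\zeta\in\C^N$. We write $Q\preceq R$ when $Q\subseteq R$ and the two boxes are either both small or both large.

\begin{Prop}\label{Prop:carl}
It holds that $\sum_{Q\preceq R}|\Gamma_Q|^2\lesssim|R|$ for every box $R$.
\end{Prop}

\begin{proof}
Let $R\in\Delta_\ell$, let $\zeta$ be a unit vector in $\Ran(\Pi_R)$, and let $\epsilon\in(0,1)$. Consider the test function
\[
f=(I+i\epsilon\ell\cD B)^{-1}(\ca_{R^*}\zeta)=\ca_{R^*}\zeta+\cD v,\qquad v=-i\epsilon\ell Bf.
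\]
We have $\|f\|+\|\cD v\|\lesssim|R|^{1/2}$ and $\|v\|\lesssim\epsilon\ell|R|^{1/2}$. Hence~\eqref{canc} with $\delta=\epsilon$ gives $|A_Rf-\zeta|\lesssim\epsilon^{1/2}$. We fix $\epsilon$, independently of $R$ and $\zeta$, so that $\re\langle f_R,\zeta\rangle\geq\frac34$.

If $Q\preceq R$, then $A_Qf=f-(\cD v-A_Q\cD v)$ on $Q^*$, and $[f]_Q\leq\ell(Q)\|\cD Bf\|_{Q^*}$. Proposition~\ref{Prop:pp} therefore gives
\begin{equation}\label{test}
\sum_{Q\preceq R}|\Gamma_Qf_Q|^2\lesssim\ell^2\|\cD Bf\|^2+\|\cD v\|^2\lesssim|R|.
\end{equation}

Let $U_1$ be the union of the boxes $Q\preceq R$ with $\re\langle f_Q,\zeta\rangle<\frac12$, and let $U_2$ be the union of those with $|f_Q|>K$. By considering maximal boxes, we obtain
\[
\tfrac34|R|\leq\tfrac12|U_1|+\|f\|\,|R\setminus U_1|^{1/2}\qquad\text{and}\qquad|U_2|\leq K^{-2}\|f\|^2.
\]
The first inequality shows that $|R\setminus U_1|\gtrsim|R|$. We can thus fix $K\geq1$ and $\beta\in(0,1)$, independently of $R$ and $\zeta$, such that $|U_1\cup U_2|\leq\beta|R|$. The maximal boxes $Q\preceq R$ that satisfy one of the two conditions are called the \textit{stopping boxes}.

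We say that $Q$ has \textit{direction} $\zeta$ when $\Gamma_Q$ has a unit eigenvector $e$ for its largest eigenvalue with $|e-\zeta|\leq1/(4K)$. If $Q\preceq R$ has direction $\zeta$ and is not contained in a stopping box, then
\[
|\Gamma_Qf_Q|\geq|\Gamma_Q||\langle f_Q,e\rangle|\geq\tfrac14|\Gamma_Q|.
\]
By~\eqref{test}, the sum of $|\Gamma_Q|^2$ over these boxes is at most $C|R|$. We repeat the argument, with the same $\zeta$, in each stopping box, and so on. This shows that the sum of $|\Gamma_Q|^2$ over all $Q\preceq R$ with direction $\zeta$ is at most $C\sum_{j\geq0}\beta^j|R|$. Finally, every $Q\preceq R$ with $\Gamma_Q\neq0$ has a direction in a fixed $1/(4K)$-net of the unit sphere of $\Ran(\Pi_R)$. Summing over this finite net proves the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:hyp}]
By~\eqref{split}, it suffices to consider $u\in\overline{\Ran(\cD)}$. Propositions~\ref{Prop:loc} and~\ref{Prop:pp} give
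\[
\int_0^\infty\|\Theta_tu\|^2\,\frac{dt}{t}\lesssim\sum_Q[u-A_Qu]_Q^2+\sum_Q[A_Qu]_Q^2\lesssim\|u\|^2+\sum_Q|\Gamma_Q|^2|u_Q|^2.
\]
Carleson's embedding theorem holds for any nested sequence of partitions, since it relies only on Doob's maximal inequality. We apply it to the small boxes and to the large boxes separately, using Proposition~\ref{Prop:carl}, to bound the last sum by $C\|u\|^2$. This proves~\eqref{Q} for all coefficients. The remaining assertions follow from Section~\ref{sec:prelim}, with $\Gamma=d$ in~\eqref{block}.
\end{proof}

\section{Appendix: Low-Frequency Estimates}\label{sec:app}

We prove Lemma~\ref{Lem:low} by reducing it to a system of ordinary differential equations. The following lemma treats the only component that has no spectral gap.

\begin{Lem}\label{Lem:ode}
Suppose that $v=(v_1,v_2)\in C_c^\infty(\R;\C^2)$, and set $w(r)=e^r$,
\[
f=(v_1'-wv_2,\ v_2'-v_2-wv_1)\qquad\text{and}\qquad E(v)=\|v'\|^2+\|wv\|^2+\|v_2\|^2.
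\]
If $\ell>0$, then there exists $z$ such that $\|v-z\|^2+\ell^2E(z)\lesssim\ell\|f\|\|v\|+\ell^2\|f\|^2$.
\end{Lem}

\begin{proof}
Set $X=\|f\|\|v\|$. We have
\[
\tfrac12\big(|v_1|^2-|v_2|^2\big)'+|v_2|^2=\re(f_1\overline{v_1}-f_2\overline{v_2}).
\]
Integrating over $\R$, and then over $(-\infty,r)$, gives
\begin{equation}\label{vir}
\|v_2\|^2\leq X\qquad\text{and}\qquad|v_1(r)|^2\leq|v_2(r)|^2+2X\quad\forall r\in\R.
\end{equation}
Integration by parts shows that $\|f\|^2=E(v)+4\re\int wv_1\overline{v_2}$. The last term has modulus at most $\frac12\|wv_1\|^2+8\|v_2\|^2$, so
\begin{equation}\label{en}
E(v)\leq2\|f\|^2+16X.
\end{equation}
When $\ell\leq1$, we can therefore take $z=v$.

When $\ell>1$, take $z=(\chi v_1,0)$, where $\chi$ equals $1$ on $(-\infty,-2\ell]$, equals $0$ on $[-\ell,\infty)$ and is affine in between. By~\eqref{vir}, we have $\int_{-2\ell}^0|v_1|^2\lesssim\ell X$ and $\|\chi wv\|^2\lesssim e^{-2\ell}X$. Since $w\geq1$ on $[0,\infty)$, it follows from~\eqref{en} that
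\[
\|v-z\|^2\leq\|v_2\|^2+\int_{-2\ell}^0|v_1|^2+\|wv_1\|^2\lesssim\ell X+\|f\|^2.
\]
Since $v_1'=f_1+wv_2$, we also have
\[
E(z)\lesssim\ell^{-2}\int_{-2\ell}^0|v_1|^2+\|f\|^2+\|\chi wv\|^2\lesssim\ell^{-1}X+\|f\|^2.
\]
These two estimates prove the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lem:low}]
First suppose that $u=(a,b)$ is smooth and compactly supported, and take the Fourier transform in $x$. For $\xi\neq0$, the exterior algebra of $\C^{n-1}$ is an orthogonal sum of planes. Each plane is spanned by a unit $k$-form $\omega$ whose interior product with $\xi$ vanishes, together with $\omega'=i|\xi|^{-1}\xi\wedge\omega$. The symbol of $d_x+d_x^*$ interchanges $\omega$ and $\omega'$ and multiplies by $|\xi|$. Write the components of $a$ and $b$ in such a plane as $\alpha_0\omega+\alpha_1\omega'$ and $\beta_0\omega+\beta_1\omega'$, and set $m=\mu_k$ and $w=e^r|\xi|$. By~\eqref{dform}, the components of $Du$ are, up to sign, the two pairs
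\begin{align}
&\big((\partial_r+m)\alpha_0-w\beta_1,\ (\partial_r-m+1)\beta_1-w\alpha_0\big),\label{pairI}\\
&\big((\partial_r-m)\beta_0-w\alpha_1,\ (\partial_r+m-1)\alpha_1-w\beta_0\big).\label{pairII}
\end{align}
Let $v$ denote $(\alpha_0,\beta_1)$ or $(\beta_0,\alpha_1)$, and let $f$ denote the corresponding pair above. The contribution of $v$ to $\cE(u)$ is
\[
E(v)=\|v'\|^2+\|wv\|^2+m^2\|v_1\|^2+(m-1)^2\|v_2\|^2.
\]
Integration by parts gives $\|f\|^2=E(v)$ for~\eqref{pairI}, and $\|f\|^2=E(v)+4\re\int wv_1\overline{v_2}$ for~\eqref{pairII}. In both cases,
\begin{equation}\label{gard}
E(v)\lesssim\|f\|^2+\|v\|^2.
\end{equation}
By Plancherel's theorem and density, $\cE(u)\lesssim\|Du\|^2+\|u\|^2$ for all $u\in\Dom(D)$.

Suppose that $n$ is even. The spectrum of the Hodge Laplacian is then contained in $\{0\}\cup[\frac14,\infty)$ by~\cite{Do}. Thus $\|u\|\leq2\|Du\|$ on $\Dom(D)\cap\overline{\Ran(D)}$, and~\eqref{low} holds with $z=u$.

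Suppose that $n$ is odd, so that $m$ is an integer. We prove~\eqref{low} for all smooth compactly supported $u$, which suffices because both sides are continuous in the graph norm of $D$. For~\eqref{pairI} we take $z=v$. The system~\eqref{pairII} is unchanged when the two components are swapped and $m$ is replaced by $1-m$, so we may assume that $m\leq0$. We then have
\[
|m|\|v_1\|^2+(1+|m|)\|v_2\|^2=\re\big(\langle f_1,v_1\rangle-\langle f_2,v_2\rangle\big)\leq\|f\|\|v\|.
\]
If $m\leq-1$, then $\|v\|\leq\|f\|$, so~\eqref{gard} allows us to take $z=v$ again. If $m=0$, then we translate $r$ by $\log|\xi|$ and take $z$ from Lemma~\ref{Lem:ode}. In every case
\[
\|v-z\|^2+\ell^2E(z)\lesssim\ell\|f\|\|v\|+\ell^2\|f\|^2,
\]
and the planes and the function $z$ can be chosen measurably in $\xi$. Summing over the planes, integrating in $\xi$ and applying the Cauchy--Schwarz inequality proves~\eqref{low}.
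\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} D.~Albrecht, X.~Duong and A.~McIntosh, \emph{Operator theory and harmonic analysis}, Proc. Centre Math. Appl. Austral. Nat. Univ. \textbf{34} (1996), 77--136.

\bibitem{AAM} P.~Auscher, A.~Axelsson and A.~McIntosh, \emph{Solvability of elliptic systems with square integrable boundary data}, Ark. Mat. \textbf{48} (2010), 253--287.

\bibitem{AHLMT} P.~Auscher, S.~Hofmann, M.~Lacey, A.~McIntosh and Ph.~Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. (2) \textbf{156} (2002), 633--654.

\bibitem{AMM} P.~Auscher, A.~McIntosh and A.~J.~Morris, \emph{Calder\'on reproducing formulas and applications to Hardy spaces}, Rev. Mat. Iberoam. \textbf{31} (2015), 865--900.

\bibitem{AMN} P.~Auscher, A.~McIntosh and A.~Nahmod, \emph{Holomorphic functional calculi of operators, quadratic estimates and interpolation}, Indiana Univ. Math. J. \textbf{46} (1997), 375--403.

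\bibitem{AMcR} P.~Auscher, A.~McIntosh and E.~Russ, \emph{Hardy spaces of differential forms on Riemannian manifolds}, J. Geom. Anal. \textbf{18} (2008), 192--248.

\bibitem{AMR} P.~Auscher, A.~J.~Morris and A.~Ros\'en, \emph{Quadratic estimates for degenerate elliptic systems on manifolds with lower Ricci curvature bounds and boundary value problems}, arXiv:2209.11529.

\bibitem{AKM} A.~Axelsson, S.~Keith and A.~McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. \textbf{163} (2006), 455--497.

\bibitem{Ba} L.~Bandara, \emph{Quadratic estimates for perturbed Dirac type operators on doubling measure metric spaces}, arXiv:1107.3905.

\bibitem{BM} L.~Bandara and A.~McIntosh, \emph{The Kato square root problem on vector bundles with generalised bounded geometry}, J. Geom. Anal. \textbf{26} (2016), 428--462.

\bibitem{BR} G.~Brocchi and A.~Ros\'en, \emph{Global quadratic estimates for degenerate elliptic operators on cylinders}, arXiv:2607.14902.

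\bibitem{CGH} D.~M.~J.~Calderbank, P.~Gauduchon and M.~Herzlich, \emph{Refined Kato inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. \textbf{173} (2000), 214--255.

\bibitem{Ch} P.~R.~Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973), 401--414.

\bibitem{CJS} R.~R.~Coifman, P.~W.~Jones and S.~Semmes, \emph{Two elementary proofs of the $L^2$ boundedness of Cauchy integrals on Lipschitz curves}, J. Amer. Math. Soc. \textbf{2} (1989), 553--564.

\bibitem{CMM} R.~R.~Coifman, A.~McIntosh and Y.~Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. (2) \textbf{116} (1982), 361--387.

\bibitem{CGQ} M.~G.~Cowling, G.~I.~Gaudry and T.~Qian, \emph{A note on martingales with respect to complex measures}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{24} (1990), 10--27.

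\bibitem{Da} H.~Davaux, \emph{An optimal inequality between scalar curvature and spectrum of the Laplacian}, Math. Ann. \textbf{327} (2003), 271--292.

\bibitem{Do} H.~Donnelly, \emph{The differential form spectrum of hyperbolic space}, Manuscripta Math. \textbf{33} (1981), 365--385.

\bibitem{DO} X.~T.~Duong and E.~M.~Ouhabaz, \emph{Complex multiplicative perturbations of elliptic operators: heat kernel bounds and holomorphic functional calculus}, Differential Integral Equations \textbf{12} (1999), 395--418.

\bibitem{Gu} B.~G\"uneysu, \emph{Covariant Schr\"odinger Semigroups on Riemannian Manifolds}, Birkh\"auser, 2017.

\bibitem{HS} W.~Hebisch and T.~Steger, \emph{Multipliers and singular integrals on exponential growth groups}, Math. Z. \textbf{245} (2003), 37--61.

\bibitem{HSU} H.~Hess, R.~Schrader and D.~A.~Uhlenbrock, \emph{Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. \textbf{15} (1980), 27--37.

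\bibitem{LM} H.~B.~Lawson and M.-L.~Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem{Mc} A.~McIntosh, \emph{On the comparability of $A^{1/2}$ and $A^{*1/2}$}, Proc. Amer. Math. Soc. \textbf{32} (1972), 430--434.

\bibitem{MN} A.~McIntosh and A.~Nahmod, \emph{Heat kernel estimates and functional calculi of $-b\Delta$}, Math. Scand. \textbf{87} (2000), 287--319.

\bibitem{Mo} A.~J.~Morris, \emph{The Kato square root problem on submanifolds}, J. Lond. Math. Soc. (2) \textbf{86} (2012), 879--910.

\bibitem{Ro} G.-C.~Rota, \emph{An ``Alternierende Verfahren'' for general positive operators}, Bull. Amer. Math. Soc. \textbf{68} (1962), 95--102.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\end{thebibliography}
\end{document}
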